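\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\sym}{\nabla^{\rm s}}
\newcommand{\ee}{\mathsf{e}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\sc Operator-norm closure of the set of elastic composites in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every dimension $d\ge2,$ we find all norm-resolvent limits of linear elasticity operators whose coefficients are bounded below by a given tensor and have no common upper bound. We treat bounded bodies, periodic media with a fixed period, and periodic media whose period tends to zero. In each case the obvious necessary conditions are sufficient, and every limit is reached by adding one stiff phase of vanishing volume fraction. For $d=2$ this settles the planar case of the closure problem that Camar-Eddine and Seppecher solved in three dimensions. It also shows that equicoercive plane elasticity, unlike plane conduction, has arbitrary non-local limits. As a further consequence, any finite set of continuous even band functions with the correct zeros is approximated uniformly by the bands of a two-phase crystal. The proof uses decompositions of quasiperiodic fields and Poincar\'e inequalities that are uniform in the quasimomentum to reduce the problem to finitely many linear constraints per cell. These are then imposed by a singular structure that costs no energy in the surrounding matrix.
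\end{abstract}

\section{Introduction}

Homogenisation preserves the form of an elliptic system as long as the contrast in its coefficients stays bounded. If one component is allowed to become arbitrarily stiff, the limit can acquire non-local terms \cite{BB} or derivatives of higher order \cite{PS}. This leads to the closure problem: to describe all limits of sequences of ordinary linearly elastic media.

In three dimensions the answer is known for Mosco convergence of energies on a bounded domain. Limits of scalar conduction energies are Dirichlet forms \cite{Mosco}, and they were characterised by Camar-Eddine and Seppecher \cite{CS02}. For elasticity the same authors proved in \cite{CS03} that every non-negative lower semicontinuous quadratic functional vanishing on rigid motions is a limit. The corresponding statement for constant elasticity tensors goes back to Milton and Cherkaev \cite{MC}. The construction in \cite{CS03} joins distant points by thin fibres that pass one another without touching, and it needs the third dimension.

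To our knowledge the planar problem has remained open, and the available results point in opposite directions. Briane and Casado-D\'iaz \cite{BCD} proved that equicoercive conduction energies in the plane have only local limits, whatever the contrast. Briane and Camar-Eddine \cite{BCE} extended this to plane elasticity under an $L^1$ bound on the coefficients, but gave an example with a second-gradient limit when the bound fails. Other higher-gradient energies have been derived from trusses and frames \cite{ASD, AS}. Guevara Vasquez, Milton and Onofrei \cite{GMO}, building on \cite{CS03, MS}, realised all balanced non-negative response matrices by planar networks of springs. Such networks stand in a vacuum. If one is embedded in a given elastic matrix, a new obstacle appears: a segment in the plane has positive capacity, so each bar, however thin, drags the matrix with it.

For periodic media one would like to control the spectrum, which calls for convergence in the operator norm. Here we know of no closure theorem for elasticity in any dimension $d\ge2.$ Existing inverse results prescribe finitely many gaps of a scalar operator \cite{Khr} or dispersion curves of chains with long-range springs \cite{Kaz}, or produce particular non-monotone branches in three-dimensional structures \cite{CKW}.

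Operator-norm estimates in periodic homogenisation are often derived from spectral perturbation theory \cite{BS}, with constants that depend on the contrast. For the estimate of Proposition \ref{uniformhom} we follow instead the scheme that Cherednichenko and D'Onofrio \cite{CD} developed for the Maxwell system on periodic singular structures; see \cite{CVZ} for a related analysis of elastic rods. They decompose each Floquet fibre, control one part by a Poincar\'e inequality that is uniform in the quasimomentum, and let the effective matrix depend on the quasimomentum. Their homogenised operator is therefore pseudo-differential. (Symbols of this kind also arise in the study of averaged solutions \cite{DGL}.) Such an inequality involves only the lower bound on the coefficients. The estimate thus survives arbitrary contrast. For the closure problem, we pass from a prescribed effective operator to finitely many constraints on a singular structure.

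It then remains to impose these constraints in the plane. The main new step is to carry all information in the form of rotations of bars. Rotations are of the order of the displacement gradient, so a linkage of any complexity can be compressed into a thin strip while the strain in the matrix stays bounded. We use three classical ideas along the way: Halmos's approximation of positive contractions by projections \cite{Halmos}, the description of braced grids by Bolker and Crapo \cite{BC}, and Kempe's principle of doing arithmetic with linkages \cite{Kempe}.

Let us describe the setting. Fix $d\ge2$ and a real symmetric positive definite linear map $A_0$ on symmetric $d\times d$ matrices. We consider the {\it periodic case}, where $O=\R^d$ and $Q=[0,1)^d,$ and the {\it bounded case}, where $O=Q=\Omega$ is a bounded connected Lipschitz domain. A field $A$ of such maps is {\it admissible} if it is measurable and bounded, $A\ge A_0,$ and, in the periodic case, $A$ is $\Z^d$-periodic. Write $\sym$ for the symmetrised gradient. For $f\in L^2(O),$ let $u=R_Af\in H^1(O)$ solve
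\begin{equation}
\label{problem}
\int_OA\sym u\cdot\sym v+\int_Ou\cdot v=\int_Of\cdot v\qquad\forall v\in H^1(O),
\end{equation}
and put $R_0:=R_{A_0}.$ We call $A$ {\it two-phase} if
\begin{equation}
\label{twophase}
A=(1+k\mathbf{1}_K)A_0,\qquad k>0,\quad K\subset O\ \text{closed}.
\end{equation}
If $A_0$ is isotropic, the two phases are isotropic and have the same Poisson ratio.

Each $R_A$ is real, satisfies $0\le R_A\le R_0$ and fixes rigid motions. In the periodic case the last property refers to its Floquet fibres, which depend continuously on the quasimomentum. We prove that there is no other restriction: for every operator $R$ with these properties and every $\eta>0$ there is a two-phase $A$ with
\begin{equation}
\label{goal}
\|R_A-R\|_{L^2(O)\to L^2(O)}<\eta,\qquad |K\cap Q|<\eta.
\end{equation}
This is Theorem \ref{main}. From it we obtain all limits of periodic homogenisation (Theorem \ref{homthm}), the closure of the set of elastic energies (Theorem \ref{moscothm}), and the closure of the set of band diagrams (Theorem \ref{bandthm}).

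Unless stated otherwise, functions take values in $\C^d,$ and the dot denotes the sesquilinear inner product. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(Q),$ and $e_\kappa(x)=\exp({\rm i}\kappa\cdot x).$ The coordinate vectors are $\ee_1,\dots,\ee_d.$ A rigid motion is an affine map $u$ with $\sym u=0.$

The paper is organised as follows. Sections \ref{spaces} and \ref{floquet} set up the fibre problems. Section \ref{poincare} contains the uniform Poincar\'e inequalities and a homogenisation estimate that is independent of the contrast. In Section \ref{closure} we state the main results and reduce them to a problem about linear constraints, which Section \ref{plane} solves in the plane. Section \ref{conseq} deals with energies and band functions, and Section \ref{further} lists questions that remain. Appendix A proves a lemma on braced grids. Appendix B gives the construction for $d\ge3.$

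\section{Spaces of quasiperiodic displacements}
\label{spaces}

In the periodic case let $\T=(\R/2\pi\Z)^d,$ and for $\kappa\in\T$ set
\[
H_\kappa=\bigl\{u\in H^1_{\rm loc}(\R^d):\ u(x+n)=e_\kappa(n)u(x)\ \ \forall n\in\Z^d\bigr\}.
\]
When $\kappa_n\to\kappa,$ we always choose convergent representatives in $\R^d.$ If $u_n\in H_{\kappa_n}$ converge weakly in $H^1(Q),$ they do so on every bounded set, and the limit is in $H_\kappa.$ In the bounded case we put $\T=\{0\}$ and $H_0=H^1(\Omega),$ and all references to periodicity and translates are to be ignored. Define
\[
a(u,v)=\int_QA_0\sym u\cdot\sym v,\qquad\langle u,v\rangle=a(u,v)+(u,v).
\]
Let $B_0(\xi)$ be the symbol of $-\divv(A_0\sym),$ so that $B_0(\xi)\ge c_0|\xi|^2I$ with $c_0>0.$ In the periodic case,
\begin{equation}
\label{parseval}
a(u,u)=\sum_{n\in\Z^d}B_0(\kappa+2\pi n)u_n\cdot u_n\qquad\text{for}\quad u=\sum_{n\in\Z^d}u_ne_{\kappa+2\pi n}\in H_\kappa.
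\end{equation}
Hence $\langle u,u\rangle^{1/2}$ is equivalent to the $H^1(Q)$ norm, uniformly in $\kappa.$ In the bounded case this is Korn's inequality.

For a family $V$ of closed subspaces $V_\kappa\subset H_\kappa$ and $F\in L^2(Q),$ denote by $R_V(\kappa)F$ the element $u\in V_\kappa$ such that $\langle u,v\rangle=(F,v)$ for all $v\in V_\kappa.$

\begin{lem}
\label{conv}
Let $V$ and $V^t$ be such families, where $t\to0$ is a positive parameter, and let $q^t$ be bounded non-negative Hermitian forms on $H^1(Q).$ Define $R^t(\kappa)$ in the same way as $R_{V^t}(\kappa),$ with $\langle\cdot,\cdot\rangle+q^t$ in place of $\langle\cdot,\cdot\rangle.$ Suppose that the following hold whenever $t_n\to0$ and $\kappa_n\to\kappa.$

{\rm (i)} If $u_n\in V^{t_n}_{\kappa_n},$ $u_n\rightharpoonup u$ in $H^1(Q),$ and $q^{t_n}(u_n,u_n)$ is bounded, then $u\in V_\kappa.$

{\rm (ii)} Every $v$ in a dense subset of $V_\kappa$ is the limit in $H^1(Q)$ of some $v_n\in V^{t_n}_{\kappa_n}$ with $q^{t_n}(v_n,v_n)\to0.$

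\noindent Then $\sup_\kappa\|R^t(\kappa)-R_V(\kappa)\|\to0$ as $t\to0.$
\end{lem}

\begin{proof}
Let $F_n\rightharpoonup F$ in $L^2(Q)$ and $u_n=R^{t_n}(\kappa_n)F_n.$ Both $\langle u_n,u_n\rangle$ and $q^{t_n}(u_n,u_n)$ are bounded, so every weak limit point $u$ lies in $V_\kappa.$ Test the equation with $v_n$ from (ii). Since $q^{t_n}(u_n,v_n)\to0$ by the Cauchy--Schwarz inequality, we find $u=R_V(\kappa)F.$ By Rellich's theorem, both $u_n$ and $R_V(\kappa)F_n$ tend to $u$ in $L^2(Q).$ It follows that
\begin{equation}
\label{contconv}
\|R^{t_n}(\kappa_n)-R_V(\kappa)\|\to0\qquad\text{whenever}\ \ t_n\to0,\ \kappa_n\to\kappa.
\end{equation}
In particular, $R^t\to R_V$ at each fixed quasimomentum. Given $\kappa_n\to\kappa,$ we can therefore choose $t_n\to0$ with $\|R^{t_n}(\kappa_n)-R_V(\kappa_n)\|\to0,$ which shows that $R_V$ is continuous. The claim now follows from (\ref{contconv}) and the compactness of $\T.$
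\end{proof}

We write $V^t\to V$ if (i) and (ii) hold with $q^t=0.$ In that case (ii) holds for all $v\in V_\kappa.$

\begin{lem}
\label{kernels}
Let $V^t\to V,$ and let $\ell^t:V^t_\kappa\to\C^m$ and $\ell:V_\kappa\to\C^m$ be bounded linear maps, defined for all $\kappa.$ Suppose that $\ell$ is onto for every $\kappa,$ and that $\ell^{t_n}(u_n)\to\ell(u)$ for every sequence as in {\rm (i)}. Then $\ker\ell^t\to\ker\ell,$ and for small $t$ the map $\ell^t$ is onto for every $\kappa.$
\end{lem}

\begin{proof}
Property (i) is clear. Choose $z_1,\dots,z_m\in V_\kappa$ that $\ell$ maps to the standard basis, and approximate them by $z_{j,n}\in V^{t_n}_{\kappa_n}.$ The matrix with columns $\ell^{t_n}(z_{j,n})$ tends to $I.$ As $\T$ is compact, this proves the last assertion. If $v\in\ker\ell$ and $v_n\to v,$ we move $v_n$ into $\ker\ell^{t_n}$ by subtracting a combination of the $z_{j,n}$ with coefficients tending to zero.
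\end{proof}

\section{Floquet transform}
\label{floquet}

In the periodic case the formula
\[
({\mathcal F}f)(\kappa)=\sum_{n\in\Z^d}f(\cdot+n)\,e_{-\kappa}(n)
\]
defines a unitary map of $L^2(\R^d)$ onto $L^2(\T;L^2(Q)),$ where $\T$ carries the normalised Lebesgue measure. It turns $R_A$ into the direct integral of the operators $R_A(\kappa)$ on $L^2(Q)$ that solve (\ref{problem}) with $O,$ $H^1(O)$ replaced by $Q,$ $H_\kappa.$ In the bounded case ${\mathcal F}$ is the identity. We identify a decomposable operator with its family of fibres. We call it {\it continuous} if the fibres are norm-continuous on $\T,$ and {\it real} if $R(-\kappa)\overline F=\overline{R(\kappa)F}.$

\begin{defi}
The class ${\mathfrak A}(A_0)$ consists of the real continuous operators $R$ such that $0\le R(\kappa)\le R_0(\kappa)$ for all $\kappa,$ and $R(0)u=u$ for every rigid motion $u\in H_0.$
\end{defi}

In the periodic case the only rigid motions in $H_0$ are the constants.

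\begin{prop}
\label{necessary}
The class ${\mathfrak A}(A_0)$ is closed in the operator norm and contains $R_A$ for every admissible $A.$
\end{prop}

\begin{proof}
The norm of a continuous operator is the supremum of the norms of its fibres, which gives the first claim. The substitution $u=e_\kappa\phi$ puts the fibre problems for $A$ on the fixed space $H_0,$ with coercive forms depending continuously on $\kappa.$ Hence $R_A$ is continuous. The bound $R_A\le R_0$ follows from the variational principle, and the other properties are immediate.
\end{proof}

By a {\it load} we mean a real $f\in L^2(O),$ with compact support in $O,$ that is orthogonal to all rigid motions of $\R^d,$ including rotations. A load defines the functional
\begin{equation}
\label{load}
\ell_f(u):=\int_Ou\cdot f=\bigl(u,({\mathcal F}f)(\kappa)\bigr),\qquad u\in H_\kappa.
\end{equation}

\section{Quasiperiodic decomposition and Poincar\'e inequality}
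\label{poincare}

We first separate finitely many modes in each fibre. In the periodic case let $\chi_\Lambda$ be the Fourier multiplier with symbol $\min\{1,(2-|\xi|/\Lambda)_+\}.$ In the bounded case let it be the spectral projection of $R_0^{-1}-I$ for the interval $[0,\Lambda^2].$ In both cases $0\le\chi_\Lambda\le I,$ $\chi_{2\Lambda}\chi_\Lambda=\chi_\Lambda,$ and $\chi_\Lambda$ commutes with $R_0.$ The operator $Y_\Lambda:=R_0^{-1/2}\chi_\Lambda$ is self-adjoint, real and continuous. Its fibres have finite rank, and it fixes the rigid motions in $H_0.$ By (\ref{parseval}), or by the spectral theorem,
\begin{equation}
\label{P1}
\|u-\chi_\Lambda u\|^2\le C\Lambda^{-2}a(u,u)\qquad\forall u\in H_\kappa,\quad\kappa\in\T.
\end{equation}
In the periodic case (\ref{parseval}) also gives
\begin{equation}
\label{P2}
\biggl\|\phi-\int_Q\phi\biggr\|^2\le\frac{1}{c_0\pi^2}\,a(e_\kappa\phi,e_\kappa\phi)\qquad\forall\phi\in H_0,\quad\kappa\in[-\pi,\pi]^d.
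\end{equation}

Let $A$ be admissible and periodic, and let $R_A^\varepsilon$ be the solution operator of (\ref{problem}) with the coefficient $A(\cdot/\varepsilon).$ In the spirit of \cite{CD}, we pose the cell problem on functions of zero mean, at the actual quasimomentum. For $\theta\in\varepsilon^{-1}[-\pi,\pi]^d$ define a Hermitian matrix by
\begin{equation}
\label{cell}
M^{\rm hom}_\varepsilon(\theta)c\cdot c=\min\biggl\{\varepsilon^{-2}\int_QA\sym u\cdot\sym u+\|u\|^2:\ u=e_{\varepsilon\theta}(c+\Psi),\ \Psi\in H_0,\ \int_Q\Psi=0\biggr\}.
\end{equation}
It is continuous in $\theta,$ equals $I$ at $\theta=0,$ and is conjugated when $\theta$ changes sign. By (\ref{parseval}) it is bounded below by $I+B_0(\theta).$ Let $r_\varepsilon(\theta)$ be its inverse, extended by zero to $\R^d.$ We write $r(D)$ for the Fourier multiplier with symbol $r.$

\begin{prop}
\label{uniformhom}
For every admissible periodic $A$ and every $\varepsilon>0,$
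\[
\bigl\|R_A^\varepsilon-r_\varepsilon(D)\bigr\|_{L^2(\R^d)\to L^2(\R^d)}\le\frac{2\varepsilon}{\pi\sqrt{c_0}}.
\]
\end{prop}

\begin{proof}
Rescale to period one, apply ${\mathcal F},$ and write $u=e_{\varepsilon\theta}\phi.$ The fibre $\widetilde R$ so obtained is the solution operator of the form in (\ref{cell}). Let $P$ be the projection onto constants. The energy estimate and (\ref{P2}) give $\|(I-P)\widetilde R\|\le\varepsilon/(\pi\sqrt{c_0}).$ Since $\widetilde R$ is self-adjoint, $\|\widetilde R-P\widetilde RP\|$ is at most twice this number.

If $F$ is constant, then $\widetilde RF$ is orthogonal, with respect to the form, to all functions of zero mean. It is therefore the minimiser in (\ref{cell}) for $c=P\widetilde RF.$ Testing with the other minimisers gives $M^{\rm hom}_\varepsilon(\theta)c=F.$ Thus $P\widetilde RP=r_\varepsilon(\theta)P,$ which is the fibre of $r_\varepsilon(D).$
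\end{proof}

\section{Description of the closure}
\label{closure}

Our main result is the following.

\begin{thm}
\label{main}
Let $d\ge2.$ In both the periodic and the bounded case, the operator-norm closure of $\{R_A:\ A\ \text{admissible}\}$ is ${\mathfrak A}(A_0).$ Moreover, for every $R\in{\mathfrak A}(A_0)$ and $\eta>0$ there is an admissible two-phase coefficient \eqref{twophase} that satisfies \eqref{goal}.
\end{thm}

Together with Proposition \ref{uniformhom}, it identifies all limits of periodic homogenisation.

\begin{thm}
\label{homthm}
A bounded operator $R$ on $L^2(\R^d)$ is the norm limit of a sequence $R_{A_n}^{\varepsilon_n},$ with $A_n$ admissible and $\varepsilon_n\to0,$ if and only if $R=r(D)$ for a continuous Hermitian matrix function $r$ such that
\begin{equation}
\label{symbols}
r(0)=I,\qquad r(-\xi)=\overline{r(\xi)},\qquad0\le r(\xi)\le\bigl(I+B_0(\xi)\bigr)^{-1}\qquad\forall\xi\in\R^d.
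\end{equation}
In that case the sequence $\varepsilon_n\to0$ can be prescribed, and the $A_n$ can be taken two-phase, with the volume fraction of the stiff phase tending to zero.
\end{thm}

\begin{proof}
If $R_{A_n}^{\varepsilon_n}\to R,$ then by Proposition \ref{uniformhom} the corresponding symbols $r_{\varepsilon_n}$ converge in $L^\infty(\R^d)$ to a symbol of $R.$ On each ball they are eventually continuous and satisfy (\ref{symbols}), so the same is true of the limit.

Conversely, let $r$ be as stated and fix $\varepsilon.$ After rescaling to period one, $r(D)$ acts on the mode $e_{\kappa+2\pi n}$ by the matrix $r(\varepsilon^{-1}(\kappa+2\pi n)).$ Since $r$ is continuous and vanishes at infinity, this operator is continuous, and by (\ref{symbols}) it belongs to ${\mathfrak A}(\varepsilon^{-2}A_0).$ It remains to apply Theorem \ref{main} with $\varepsilon^{-2}A_0$ in place of $A_0$ and $\eta=\varepsilon.$
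\end{proof}

\begin{rmk}
One can take $r=(I+B_0+B)^{-1}$ for any continuous $B\ge0$ with $B(0)=0$ and $B(-\xi)=\overline{B(\xi)}.$ This includes non-negative strain-gradient terms of any order, fractional powers, and interactions at a finite distance.
\end{rmk}

In view of Proposition \ref{necessary}, only (\ref{goal}) requires proof. We begin with two reductions. For loads $f_1,\dots,f_m,$ let $F(\kappa):\C^m\to L^2(Q)$ be the operator with columns $F_j(\kappa)=({\mathcal F}f_j)(\kappa),$ and put
\begin{equation}
\label{woodbury}
R^f:=\bigl(R_0^{-1}+FF^*\bigr)^{-1}=R_0-R_0F\bigl(I+F^*R_0F\bigr)^{-1}F^*R_0.
\end{equation}

\begin{prop}
\label{springs}
Every $R\in{\mathfrak A}(A_0)$ is a norm limit of operators of the form $R^f.$
\end{prop}

\begin{proof}
Set $N=R_0-R,$ so that $0\le N\le R_0\le I.$ By (\ref{P1}),
\[
\|(I-\chi_\Lambda)N^{1/2}\|\le\|(I-\chi_\Lambda)R_0^{1/2}\|\le C\Lambda^{-1}.
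\]
Hence, for $0<s<1,$ the operator $R':=R_0-(1-s)\chi_\Lambda N\chi_\Lambda$ satisfies $\|R'-R\|\le s+C\Lambda^{-1}.$ Define
\[
S=(1-s)Y_\Lambda NY_\Lambda,\qquad G=Y_{2\Lambda}S(I-S)^{-1}Y_{2\Lambda}.
\]
Here $0\le S\le(1-s)I$ and $\chi_{2\Lambda}S=S=S\chi_{2\Lambda}.$ It follows that $R_0^{1/2}GR_0^{1/2}=S(I-S)^{-1},$ and therefore
\[
(R_0^{-1}+G)^{-1}=R_0^{1/2}(I-S)R_0^{1/2}=R'.
\]
The operator $G$ is non-negative, real and continuous. Its fibres have finite rank, and $G(0)$ annihilates the rigid motions in $H_0.$ The resolvent depends continuously on $G\ge0,$ so it suffices to approximate $G$ by operators $FF^*.$

Let $\{\varphi_j\}$ be a real orthonormal basis of $L^2(Q),$ and put $G_j(\kappa)=G(\kappa)^{1/2}\varphi_j.$ The sums $\sum_{j\le m}(\cdot,G_j)G_j$ increase to $G(\kappa)$ in norm, uniformly in $\kappa$ by Dini's theorem. Each $G_j$ is continuous on $\T,$ satisfies $G_j(-\kappa)=\overline{G_j(\kappa)},$ and at $\kappa=0$ is orthogonal to the rigid motions in $H_0.$ We show that it is a uniform limit of transforms of loads.

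In the bounded case, cut $G_j$ off near $\partial\Omega.$ Then restore the orthogonality by adding a small rigid motion multiplied by the indicator of a fixed ball.

In the periodic case, the Fej\'er means of $G_j$ converge uniformly and have the form ${\mathcal F}f,$ with $f\in L^2(\R^d)$ real and compactly supported. The vector $\int f=\int_Q({\mathcal F}f)(0)$ is small, and we subtract $\mathbf{1}_Q\int f.$ To remove the moment, take a real scalar $\zeta\in C_0^\infty(\R^d)$ with $\int\zeta=1,$ and set $\zeta_\sigma=\sigma^{-d}\zeta(\cdot/\sigma).$ For real skew-symmetric matrices $W,W'$ one has
\[
\int W\nabla\zeta_\sigma=0,\qquad\int W\nabla\zeta_\sigma\cdot W'x=-W\cdot W'.
\]
So $f+W\nabla\zeta_\sigma$ is a load for a suitable $W$ independent of $\sigma.$ Finally, ${\mathcal F}(W\nabla\zeta_\sigma)=O(\sigma^{-1})$ uniformly as $\sigma\to\infty.$
\end{proof}

Next we replace the added energy $\sum_j|\ell_{f_j}(u)|^2$ by constraints. They force the matrix itself to store this energy, in fluctuations of small $L^2$ norm. This is a quantitative form of the dilation argument of \cite{Halmos}.

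\begin{prop}
\label{constraints}
For any loads $f_1,\dots,f_m$ and $\eta>0$ there are loads $g_1,\dots,g_m$ with the following properties. The map $\ell=(\ell_{g_1},\dots,\ell_{g_m}):H_\kappa\to\C^m$ is onto for every $\kappa,$ and its kernels $V_\kappa$ satisfy $\sup_\kappa\|R_V(\kappa)-R^f(\kappa)\|<\eta.$
\end{prop}

\begin{proof}
Take smooth real fields $w_1,\dots,w_m$ with disjoint compact supports in a ball of radius $s$ inside $Q,$ normalised by $a(w_j,w_j)=1.$ The Korn and Friedrichs inequalities give $\|w_j\|\le Cs.$ By quasiperiodic extension, $w_j\in H_\kappa$ for every $\kappa.$ The fields $g_j=f_j+\divv(A_0\sym w_j)$ are loads, and by (\ref{load}),
\[
\ell_{g_j}(u)=(u,F_j)-a(u,w_j)=\langle u,Z_j\rangle,\qquad Z_j:=R_0F_j-w_j+R_0w_j.
\]
Let $Z:\C^m\to L^2(Q)$ have columns $Z_j,$ and let $\Sigma_{ij}=\langle Z_j,Z_i\rangle.$ Using the identity $\langle R_0h,v\rangle=(h,v),$ we find
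\[
Z=R_0F+O(s),\qquad\Sigma=I+F^*R_0F+O(s),
\]
uniformly in $\kappa.$ For small $s$ the matrix $\Sigma$ is invertible, so $\ell$ is onto. The operator $R_V$ is $R_0$ followed by the $\langle\cdot,\cdot\rangle$-orthogonal projection onto $V_\kappa,$ that is, $R_V=R_0-Z\Sigma^{-1}Z^*.$ By (\ref{woodbury}) this equals $R^f+O(s).$
\end{proof}

It remains to approximate $R_V$ by the resolvents of two-phase media. The loads $g_j,$ the map $\ell$ and the family $V$ are fixed from now on.

\section{Proof of Theorem \ref{main}: constraints imposed by plane frameworks}
\label{plane}

In this section $d=2.$ Let $J$ be the rotation through $\pi/2.$ A rigid motion has the form $c+\omega Jx,$ and we call $\omega\in\C$ its {\it rotation}.

A {\it framework} $X$ is a periodic family of closed segments in $O,$ finite up to translates, any two of which are disjoint or meet only at a common end. The segments are called {\it bars} and their ends {\it joints}. We use the same letter for the union of the bars. A {\it flex} is a continuous map $X\to\C^2$ that agrees on each bar with a rigid motion. Equivalently, it is an assignment of displacements $U_v$ to the joints such that $(U_{v'}-U_v)\cdot(v'-v)=0$ for every bar $[v,v'].$ Let $V_\kappa(X)$ be the closed subspace of those $u\in H_\kappa$ whose trace on each bar $b$ agrees with a rigid motion, and let $\omega_b(u)$ be the rotation of that motion.

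\begin{lem}
\label{patch}
Let $u\in V_\kappa(X).$

{\rm (a)} The trace of $u$ on $X$ is a flex, and it has a $\kappa$-quasiperiodic Lipschitz extension $\psi$ to $O.$

{\rm (b)} Let $\kappa_n\to\kappa,$ and let $Y_n$ be closed periodic sets with $\sup_{Y_n}\dist(\cdot,X)\to0.$ Let $\psi_n:Y_n\to\C^2$ be $\kappa_n$-quasiperiodic and uniformly Lipschitz, with $\sup_{Y_n\cap Q}|\psi_n-\psi|\to0.$ Then $u$ is the limit in $H^1(Q)$ of functions $u_n\in H_{\kappa_n}$ that are continuous near $Y_n$ and equal $\psi_n$ on $Y_n.$
\end{lem}

\begin{proof}
(a) Let two bars leave a joint $v$ in the unit directions $\tau,\tau'.$ Integration over circular arcs gives, for small $s_0,$
\[
\int_0^{s_0}\bigl|u(v+s\tau)-u(v+s\tau')\bigr|^2\frac{ds}{s}\le2\pi\int_{|x-v|<s_0}|\nabla u|^2.
\]
Hence the two rigid motions agree at $v.$ The flex is Lipschitz because the bars meet at positive angles. Extend each real component of the periodic function $e_{-\kappa}u|_X$ by McShane's formula, which preserves periodicity and the Lipschitz constant, and multiply by $e_\kappa.$

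(b) The periodic functions $h_n=e_{-\kappa_n}\psi_n-e_{-\kappa}\psi$ on $Y_n$ are uniformly Lipschitz, and $s_n:=\sup|h_n|\to0.$ Extend their real components as before, and truncate them at the levels $\pm(s_n-\dist(x,Y_n))_+.$ The resulting functions have bounded gradients and are supported in shrinking neighbourhoods of $X,$ so $h_n\to0$ in $H^1(Q).$

The function $e_{-\kappa}(u-\psi)$ has zero trace on $X.$ It is therefore a limit in $H^1(Q)$ of periodic functions that vanish near $X.$ (Truncate it, apply logarithmic cut-offs at the joints, and use the zero trace on each side of each bar.) Passing through these approximations slowly enough, we obtain $w_n\to e_{-\kappa}(u-\psi)$ with $w_n=0$ near $Y_n.$ Set $u_n=e_{\kappa_n}(e_{-\kappa}\psi+h_n+w_n).$
\end{proof}

\subsection{Transfer of the constraints to a singular structure}

Let $N\ge4$ be even, $\delta=N^{-1},$ and $\rho=N^{-2}.$ Consider the lines $x_1\pm x_2\in\delta\Z,$ and call the points of $\rho\Z^2$ on them {\it nodes}. The crossings of the lines are nodes. Two consecutive nodes on a line are opposite vertices of a lattice square of side $\rho.$ We join them by two sides of that square, which meet at a point that we call a {\it corner}.

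At a crossing $p$ we use the corners
\[
p+\rho\ee_1,\qquad p+\rho\ee_2,\qquad p-\rho\ee_1,\qquad p-\rho\ee_2
\]
for the steps in the directions $(1,1),$ $(-1,1),$ $(-1,-1),$ $(1,-1),$ respectively. For all other steps we use the lower of the two possible corners. No corner is a node, by the parity of $(x_1+x_2)/\rho.$ Only the four lattice neighbours of a crossing could serve two steps, so the chosen corners are distinct.

We obtain a connected periodic framework $\Gamma_N$ with the following property:
\begin{equation}
\label{corners}
\begin{gathered}
\text{each bar joins a node to a corner, and each corner belongs}\\
\text{to exactly one horizontal and one vertical bar.}
\end{gathered}
\end{equation}
Its faces are polygons bounded by four staircases and have diameter at most $2\delta.$ In the bounded case, fix a connected compact subset of $\Omega$ containing the supports of the $g_j.$ Keep only the faces whose closures meet this set, and let $\Gamma_N$ be the union of their boundaries. For large $N$ this is a connected framework in $\Omega,$ and it still satisfies (\ref{corners}).

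\begin{prop}
\label{net}
For every $\eta>0$ there are a framework $\Gamma=\Gamma_N$ and rational numbers $\alpha_{jb},$ indexed by $j=1,\dots,m$ and the bars of $\Gamma,$ with the following properties. Only finitely many $\alpha_{jb}$ are non-zero, and $\sum_b\alpha_{jb}=0$ for each $j.$ The map
\[
\alpha(u):=\Bigl(\sum_b\alpha_{jb}\,\omega_b(u)\Bigr)_{j=1}^m
\]
takes $V_\kappa(\Gamma)$ onto $\C^m$ for every $\kappa.$ Its kernels $W_\kappa$ satisfy $\sup_\kappa\|R_W(\kappa)-R_V(\kappa)\|<\eta.$
\end{prop}

\begin{proof}
We first show that $V(\Gamma_N)\to H$ as $N\to\infty.$ Property (i) is trivial. For (ii), let $u\in H_\kappa$ be the restriction to $O$ of a smooth function on $\R^2,$ and sample $e_{\kappa_n-\kappa}u$ on $\rho\Z^2.$ At each corner, replace the first component of the sample by that at the node joined to it horizontally. Replace the second component by that at the node joined to it vertically. By (\ref{corners}), the bilinear interpolant of the new values belongs to $V_{\kappa_n}(\Gamma_N).$ The values have changed by $O(\rho),$ so the gradient of the interpolant has changed by $O(1)$ on a set of area $O(\rho/\delta)$ in $Q.$ Hence the interpolants converge to $u$ in $H^1(Q).$

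For a flex $u,$ let $Eu$ be its componentwise harmonic extension to the faces. If $u\in V_\kappa(\Gamma_N),$ then on each face $\Delta$ we have the Weyl decomposition
\[
u=Eu+(u-Eu),\qquad u-Eu\in H^1_0(\Delta),
\]
in which the gradients of the two terms are orthogonal. The Friedrichs inequality on $\Delta$ yields
\begin{equation}
\label{P3}
\|u-Eu\|_{L^2(\Delta)}\le C\delta\|\nabla u\|_{L^2(\Delta)},
\end{equation}
with an absolute constant. The supports of the $g_j$ meet a fixed number of period cells, so
\[
|\ell(u)-\ell(Eu)|\le C\delta\|u\|_{H^1(Q)}\qquad\forall u\in V_\kappa(\Gamma_N),
\]
uniformly in $N$ and $\kappa.$

The quantity $\ell_{g_j}(Eu)$ is a real linear combination of the components of finitely many joint displacements. It vanishes on rigid motions, because $E$ reproduces affine maps. Along a bar $b=[v,v']$ one has $U_{v'}-U_v=\omega_bJ(v'-v).$ Since $\Gamma_N$ is connected, invariance under translations lets us write $\ell_{g_j}(Eu)=\sum_b\alpha_{jb}\omega_b,$ a finite sum with real coefficients that is valid for every flex. Taking $u=Jx$ gives $\sum_b\alpha_{jb}=0.$

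By the trace theorem, $|\omega_b(u)|\le C_N\|u\|_{H^1(Q)}.$ We can therefore replace the $\alpha_{jb}$ by rational numbers with zero sums and keep the bound $|\ell(u)-\alpha(u)|\le C\delta\|u\|_{H^1(Q)}.$ Lemmas \ref{kernels} and \ref{conv} complete the proof.
\end{proof}

\subsection{Transmission of rotations}

Consider the grid of unit bars in the square $[0,L]^2,$ where $L$ is an integer. For a flex, the first component of the displacement is constant along horizontal lines and the second along vertical lines. Hence the flexes are given by
\begin{equation}
\label{grid}
U_{(i,j)}=U_{(0,0)}-(r_1+\dots+r_j)\ee_1+(c_1+\dots+c_i)\ee_2,
\end{equation}
with arbitrary $r_j,c_i.$ Here $r_j$ is the rotation of the vertical bars in the $j$th row of squares, and $c_i$ is that of the horizontal bars in the $i$th column. We call these numbers the {\it signals} of the rows and columns. The next lemma is proved in Appendix A.

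\begin{lem}
\label{box}
Fix a non-empty finite set of rows and columns, called terminals. Fix also a finite system of homogeneous linear equations for their signals, with rational coefficients, that holds when all the signals are equal. For every large $L$ one can add bars to the grid, and subdivide some interior bars, so as to obtain a framework in $[0,L]^2$ with the following property. Its flexes satisfy \eqref{grid}, and the terminal signals define a linear bijection from the flexes with $U_{(0,0)}=0$ onto the solutions of the system.
\end{lem}

\begin{prop}
\label{thicken}
Let $\Gamma,$ $\alpha$ and $W$ be as in Proposition \ref{net}. For small $t>0$ there are frameworks $X_t$ such that $V(X_t)\to W.$ Moreover, for each small $t$ and each sequence $\kappa_n\to\kappa,$ every $\kappa$-quasiperiodic flex of $X_t$ is a pointwise limit of $\kappa_n$-quasiperiodic flexes.
\end{prop}

\begin{proof}
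{\it Step 1: construction.} For each $j$ choose a joint $v_j$ of $\Gamma.$ For each bar $b$ with $\alpha_{jb}\ne0,$ choose a simple path in $\Gamma,$ possibly trivial, from an end of $b$ to $v_j.$ Consider these paths together with all their translates, each labelled by $j,$ $b$ and the translation. Let $M_b-1$ be the number of labelled paths that contain a given bar $b,$ and let $M=\max_bM_b<\infty.$

Replace each joint $v$ by the {\it box} $v+[0,Lt]^2,$ which carries a grid of mesh $t.$ Here $L\ge2M$ is a large integer independent of $t.$ Let $b=[v,v+\rho\ee_1]$ be a horizontal bar, and let $p\in\{0,1\}$ be the parity of the first coordinate of $v/\rho.$ Join the facing sides of the two boxes by horizontal bars at the heights $(pM+i)t$ above $v,$ for $i=0,\dots,M_b.$ These long bars bound $M_b$ thin rectangles, which we call the {\it lanes} of $b.$ Add a diagonal to the first lane. Treat vertical bars in the same way, with columns in place of rows.

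By the parity rule, the lanes that reach a given box continue distinct rows and columns of it. These are its terminals. The construction is periodic because $1/\rho$ is even.

In a rectangle of four bars, opposite sides have equal rotations, and a diagonal makes all four equal. So the long bars replacing $b$ have a common rotation $\omega_b,$ each lane has the same signal at both ends, and the signal of the first lane is $\omega_b.$ Assign the other lanes of $b$ to the paths that contain $b,$ in a periodic way. Using Lemma \ref{box}, scaled by $t,$ make the boxes impose the following equations and their translates:
\begin{itemize}
\item the first lane of $b$ and the successive lanes of the path from $b$ to $v_j$ have equal signals;
\item the signals $s_{jb}$ that arrive at $v_j$ in this way satisfy $\sum_b\alpha_{jb}s_{jb}=0.$
\end{itemize}
There are finitely many boxes up to translation, so one value of $L$ serves for all. This defines $X_t.$

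{\it Step 2: flexes.} In a flex of $X_t,$ the signal of every lane is one of the numbers $\omega_b.$ The flex of the box at $v$ is determined by these signals and the displacement $U_v$ of the point $v.$ Once the signals match at both ends of the lanes of $b,$ the condition on one long bar implies those on the others. By (\ref{grid}), the flexes of $X_t$ therefore correspond bijectively to the solutions $(U,\omega)$ of
\begin{equation}
\label{system}
U_{v'}-U_v-\omega_bJ(v'-v)-t\sigma_b(\omega)=0\quad\text{for all}\ b=[v,v'],\qquad\quad\sum_b\alpha_{jb}\omega_b=0,
\end{equation}
where the last equations are imposed together with their translates. Here $\sigma_b$ is a linear function of finitely many rotations. It is independent of $t$ and commutes with lattice translations.

For $\kappa$-quasiperiodic $(U,\omega),$ the system (\ref{system}) reduces to a finite one, whose matrix $T_{t,\kappa}$ is continuous in $(t,\kappa).$ The kernel of $T_{0,\kappa}$ consists of the $\kappa$-quasiperiodic flexes of $\Gamma$ with $\alpha=0.$

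We claim that $T_{0,\kappa}$ is onto. In the first group of equations, set $U=0$ at the nodes. By (\ref{corners}), any prescribed components along the bars are produced by moving the corners. The transverse components are then matched by the $\omega_b.$ Finally, we adjust the second group by adding a flex of $\Gamma,$ which is possible because $\alpha$ is onto.

By compactness, $T_{t,\kappa}$ is onto for all $\kappa$ and all small $t\ge0.$ The orthogonal projection onto its kernel is thus continuous in $(t,\kappa).$ This proves the second assertion.

{\it Step 3: property} (i). Let $u_n\in V_{\kappa_n}(X_{t_n})$ converge weakly to $u.$ The long bars replacing $b$ are parallel to it, at distance $O(t_n).$ On any compact subsegment of the interior of $b,$ the traces of $u_n$ on $b$ and on such a parallel differ by $O(t_n^{1/2})$ in $L^2.$ Since the trace map is compact, $u$ is rigid on $b,$ and $\omega_b(u)$ is the limit of the rotations of the long bars. The last equations in (\ref{system}) pass to the limit, so $u\in W_\kappa.$

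{\it Step 4: property} (ii). Let $u\in W_\kappa$ have the flex $(U,\omega)$ on $\Gamma.$ By Step 2 there are $(U^n,\omega^n)\in\ker T_{t_n,\kappa_n}$ converging to $(U,\omega).$ Let $Y_n$ be the union of the closed boxes and lanes. We extend the corresponding flex of $X_{t_n}$ to a continuous quasiperiodic function $\psi_n$ on $Y_n.$

On a lane, the flex is the restriction of an affine map whose gradient is bounded by the rotations of the sides. On a box it has the form $U_v^n+t_nh_n((x-v)/t_n),$ where $h_n$ stays bounded in the finite-dimensional space of flexes of a fixed framework. We extend $h_n$ to $[0,L]^2$ with bounded Lipschitz constant. Thus $|\nabla\psi_n|\le C$ on $Y_n.$

For large $n,$ any two points of $Y_n$ at distance less than $\rho/4$ lie in the union of one box and the lanes attached to it. Within that union they are joined by a path that is monotone in both coordinates. As the $\psi_n$ are also uniformly bounded, they are uniformly Lipschitz. On the box at $v$ and on the lanes of $b=[v,v']$ we have
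\[
\psi_n(x)=U_v^n+\omega_b^nJ(x-v)+O(t_n).
\]
Lemma \ref{patch}(b), with $X=\Gamma,$ now provides $u_n\in V_{\kappa_n}(X_{t_n})$ converging to $u.$
\end{proof}

\subsection{Conclusion of proof: passage to two phases}

Fix a small $t$ and put $X=X_t.$ Let $K_\vartheta$ be the union of the closed rhombi with acute angle $\vartheta$ whose long diagonals are the bars of $X.$ For small $\vartheta$ the rhombi lie in $O$ and meet only at joints, where they are separated by angles bounded away from zero. Also $|K_\vartheta\cap Q|=O(\vartheta).$

By the Korn and trace inequalities there is a constant $c(\vartheta)$ such that, for each bar $b$ with rhombus $\Diamond_b,$
\[
\min_{w\ {\rm rigid}}\|u-w\|_{L^2(b)}\le c(\vartheta)\|\sym u\|_{L^2(\Diamond_b)}.
\]
Set $k=(c(\vartheta)/\vartheta)^2.$ We apply Lemma \ref{conv} with the parameter $\vartheta,$ the spaces $H_\kappa,$ the limit family $V(X),$ and the forms
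\[
q^\vartheta(u,v)=k\int_{K_\vartheta\cap Q}A_0\sym u\cdot\sym v.
\]
The operators in that lemma are the fibres of $R_A$ for $A=(1+k\mathbf{1}_{K_\vartheta})A_0.$

If $q^{\vartheta_n}(u_n,u_n)$ is bounded, the trace of $u_n$ on each bar is within $O(\vartheta_n)$ of a rigid motion. This gives (i). For (ii), let $u\in V_\kappa(X).$ By Proposition \ref{thicken}, its flex is a limit of $\kappa_n$-quasiperiodic flexes. Extend these rigidly from the bars to the rhombi. The extensions are uniformly Lipschitz on $K_{\vartheta_n},$ because of the separation of angles. Lemma \ref{patch}(b) yields $u_n\to u$ with $q^{\vartheta_n}(u_n,u_n)=0.$

Hence $R_A\to R_{V(X)}$ uniformly in $\kappa$ as $\vartheta\to0.$ Together with Propositions \ref{springs}, \ref{constraints}, \ref{net}, \ref{thicken} and Lemma \ref{conv}, this shows that in the chain
\[
R,\qquad R^f,\qquad R_V,\qquad R_W,\qquad R_{V(X_t)},\qquad R_A
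\]
each operator can be chosen arbitrarily close to the preceding one, uniformly in $\kappa.$ Theorem \ref{main} is proved for $d=2.$ For $d\ge3,$ the approximation of $R_V$ is carried out in Appendix B. \qed

\section{Limit energies and band functions}
\label{conseq}

Consider the bounded case. On $L^2(\Omega;\R^d)$ set ${\mathcal E}_A(u)=\int_\Omega A\sym u\cdot\sym u$ for $u\in H^1(\Omega),$ and ${\mathcal E}_A(u)=+\infty$ otherwise. Let ${\mathfrak Q}$ be the set of lower semicontinuous quadratic functionals ${\mathcal E}:L^2(\Omega;\R^d)\to[0,+\infty]$ that vanish on rigid motions.

The resolvent $R_{\mathcal E}$ takes $f$ to the minimiser of ${\mathcal E}(u)+\|u\|^2-2(f,u),$ and we extend it complex-linearly. Mosco convergence of closed quadratic forms, not necessarily densely defined, is equivalent to strong convergence of their resolvents \cite[Theorem 2.4.1]{Mosco}.

\begin{thm}
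\label{moscothm}
Let $d\ge2.$

{\rm (a)} The Mosco closure of $\{{\mathcal E}_A:\ A\ \text{admissible}\}$ is $\{{\mathcal E}\in{\mathfrak Q}:\ {\mathcal E}\ge{\mathcal E}_{A_0}\}.$ Two-phase coefficients suffice.

{\rm (b)} The Mosco closure of the set of all ${\mathcal E}_A,$ with $A$ bounded and uniformly positive definite, is ${\mathfrak Q}.$ Coefficients of the form $\gamma(1+k\mathbf{1}_K)A_0,$ $\gamma>0,$ suffice.
\end{thm}

\begin{proof}
Mosco limits of quadratic functionals are quadratic and lower semicontinuous. They inherit the vanishing on rigid motions, as well as any lower semicontinuous lower bound. This gives one inclusion in each part.

If ${\mathcal E}\in{\mathfrak Q}$ and ${\mathcal E}\ge{\mathcal E}_{A_0},$ then $R_{\mathcal E}\in{\mathfrak A}(A_0).$ Hence (a) follows from Theorem \ref{main}.

For general ${\mathcal E}\in{\mathfrak Q}$ and $0<s<1,$ put $R_s=(1-s)R_{\mathcal E}+sI$ and ${\mathcal A}_0=R_0^{-1}-I.$ The operator $R_s^{-1}\ge I$ is bounded and fixes rigid motions. Hence $(\gamma{\mathcal A}_0+R_s^{-1})^{-1}\in{\mathfrak A}(\gamma A_0).$ As $\gamma\to0,$ these contractions converge strongly to $R_s,$ since the error is $O(\gamma)$ on the dense set $R_s^{-1}{\rm dom}({\mathcal A}_0).$ The strong topology is metrisable on contractions, so (b) follows from Theorem \ref{main} by a diagonal argument.
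\end{proof}

For $d=3,$ the description of the closure in part (b) is the theorem of \cite{CS03}. For $d=2,$ part (a) shows for example that ${\mathcal E}_{A_0}(u)+|\int_\Omega\sigma\cdot\sym u|^2$ is a limit of equicoercive energies for every $\sigma\in L^2(\Omega;\R^{2\times2}).$ By \cite{BCD}, such non-local limits cannot occur in plane conduction.

In the periodic case, let $\lambda_1^A(\kappa)\le\lambda_2^A(\kappa)\le\dots$ be the eigenvalues of $R_A(\kappa)^{-1}-I.$ They are continuous, even and non-negative, and the first $d$ of them vanish at $\kappa=0.$

\begin{thm}
\label{bandthm}
Let $n\ge d\ge2,$ and let $0\le\lambda_1\le\dots\le\lambda_n$ be continuous even functions on $\T$ with $\lambda_d(0)=0.$ For every $\eta>0$ there is a periodic coefficient $A=\gamma(1+k\mathbf{1}_K)A_0$ such that
\[
\max_{j\le n}\,\max_{\kappa\in\T}\bigl|\lambda_j^A(\kappa)-\lambda_j(\kappa)\bigr|<\eta,\qquad\min_{\kappa\in\T}\lambda_{n+1}^A(\kappa)>\eta^{-1}.
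\]
\end{thm}

\begin{proof}
Let $\{\varphi_j\}$ be a real orthonormal basis of $L^2(Q)$ that begins with $\ee_1,\dots,\ee_d,$ and fix $\Lambda>\eta^{-1}+\max\lambda_n.$ Define $G(\kappa)\varphi_j=\lambda_j(\kappa)\varphi_j$ for $j\le n,$ and $G(\kappa)\varphi_j=\Lambda\varphi_j$ for $j>n.$ With ${\mathcal A}_0=R_0^{-1}-I,$ the operator $(\gamma{\mathcal A}_0+G+I)^{-1}$ belongs to ${\mathfrak A}(\gamma A_0).$

By the min-max principle, the eigenvalues $\mu_j(\kappa)$ of $\gamma{\mathcal A}_0(\kappa)+G(\kappa)$ satisfy $\mu_j\ge\lambda_j$ for $j\le n,$ and $\mu_{n+1}\ge\Lambda.$ Choose smooth orthonormal functions, compactly supported in the interior of $Q,$ that are close to $\varphi_1,\dots,\varphi_n$ in $L^2(Q).$ They belong to every $H_\kappa.$ Using them as trial functions, we obtain $\mu_j\le\lambda_j+\eta/2$ on $\T$ for $j\le n$ and small $\gamma.$

It remains to apply Theorem \ref{main}, since the ordered eigenvalues of two compact non-negative operators differ by at most the norm of their difference.
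\end{proof}

\section{Further developments of the method}
\label{further}

{\bf 1.} The proof passes through successive limits and gives no bound on the contrast $k,$ or on the size of the smallest detail, in terms of $\eta.$ By \cite{BCE}, a non-local limit in the plane requires coefficients that are unbounded in $L^1.$ We do not know the optimal rate of growth.

\medskip\noindent
{\bf 2.} The mass density is constant throughout the paper. With a variable density one expects limits that depend on the frequency in a non-trivial way, as for the networks in \cite{MS, GMO}. That closure problem is not treated here.

\medskip\noindent
{\bf 3.} Our frameworks work through infinitesimal flexes. The results therefore concern the linearised theory only.

\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

\section*{Appendix A: Proof of Lemma \ref{box}}

We first rewrite the system, with the help of auxiliary variables, as a list of relations
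\begin{equation}
\label{mean}
x+y=2z.
\end{equation}
The equality $x=z$ is the special case $y=x.$ Fix one terminal signal $o.$ The coefficients of each equation sum to zero, so after clearing denominators it equates two sums of terms of the form $x-o.$ To form $(x-o)+(y-o),$ introduce new variables $w,z$ with
\[
x+y=2w,\qquad z+o=2w.
\]
Then $z-o$ is the required sum. An empty sum is represented by $z=o.$ In this way the system becomes a list of relations (\ref{mean}), and the auxiliary variables are linear functions of the terminal signals.

We use two kinds of additional bars. By (\ref{grid}), the rising diagonal of the square in column $i$ and row $j$ imposes $c_i=r_j.$ We say that it {\it ties} this column to this row. Likewise, the segment from $(i-1,j-1)$ to $(i,j+1)$ imposes
\begin{equation}
\label{knight}
r_j+r_{j+1}=2c_i.
\end{equation}

The second segment crosses one interior bar of the grid. We put a joint at the crossing, a standard device for planar networks (cf.\ \cite{GMO}). This does not change the conditions on the old joints. Indeed, for each of the two segments, the two half-bars require the new joint and both ends to have the same displacement along the segment. The two directions are independent. So the displacement of the new joint exists precisely when the original two conditions hold, and it is then unique.

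Give each variable a row. A terminal row serves for its own signal. A terminal column is tied to a fresh row, and each auxiliary variable receives a fresh row. For each relation (\ref{mean}), take two adjacent fresh rows $j,j+1$ and three fresh columns. Tie the first column to row $j$ and to the row of $x.$ Tie the second to row $j+1$ and to the row of $y.$ Tie the third to the row of $z,$ and place in it the segment that imposes (\ref{knight}). No square is used twice, and together these bars impose exactly (\ref{mean}).

Finally, take $L$ so large that at least one column is unused. Tie every unused column to the row of $o,$ and every unused row to one of these columns. All signals are now determined by the terminal ones, and the latter are subject to the given system and nothing else. \qed

\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}

\section*{Appendix B: Approximation of $R_V$ for $d\ge3$}

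Segments now have zero capacity and can avoid one another. As in \cite{CS03, MS}, we can therefore use linkages of long thin rods.

\subsection*{B.1 Transfer of the constraints to rigid balls}

Let $\delta=N^{-1}$ and $\rho=\delta^{d/(d-1)},$ so that $\rho/\delta\to0.$ Let $B_p$ be the closed balls of radius $\rho$ centred at the points $p\in\delta\Z^d.$ In the bounded case keep only the vertices $p$ of those lattice cubes that meet the supports of the $g_j.$ Let $V^N_\kappa$ consist of the $u\in H_\kappa$ that are rigid on each ball.

A smooth function can be made constant on each ball by changing its gradient by $O(1)$ on the doubled balls, whose volume fraction tends to zero. Hence $V^N\to H.$

Let $U_p$ be the mean of $u$ over $B_p,$ and let $Eu$ be the multilinear interpolant of these values. The Sobolev--Poincar\'e inequality gives
\[
\int_{|x-p|<d\delta}|u-U_p|^2\le C\delta^d\rho^{2-d}\int_{|x-p|<d\delta}|\nabla u|^2,\qquad\delta^d\rho^{2-d}=\rho.
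\]
So $\alpha(u):=\ell(Eu)$ satisfies $|\alpha(u)-\ell(u)|\le C\rho^{1/2}\|u\|_{H^1(Q)},$ uniformly in $\kappa.$ Each component $\alpha_j$ is a real linear function of finitely many $U_p$ and vanishes on rigid motions. By Lemmas \ref{kernels} and \ref{conv}, we can fix $N$ so that $\alpha:V^N_\kappa\to\C^m$ is onto for all $\kappa,$ the operator $R_{\ker\alpha}$ is uniformly close to $R_V,$ and the balls have small volume fraction.

For this fixed $N,$ choose a smooth map $\Phi:\R^d\to\R^d$ such that $\Phi(x)-x$ is periodic and $\Phi=p$ on $B_p.$ Multiplication by $e_{\kappa_n-\kappa}\circ\Phi$ maps $V^N_\kappa$ to $V^N_{\kappa_n}.$ Hence the constant family satisfies $V^N\to V^N.$ By the same two lemmas, $\alpha$ may be replaced by any sufficiently close linear function of the rigid motions of a fixed finite set of balls.

\subsection*{B.2 Linkages}

Let $O'$ be the complement of the balls in $O,$ which is open and connected. A {\it linkage} is a finite sequence of joints in $O',$ each attached by $d$ bars of independent directions to earlier joints or to points of the spheres $\partial B_p.$ The bars lie in $O',$ except for ends on the spheres, where they are transversal. For the moment we ignore intersections, so that linkages can be superposed.

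If no bar changes its length, to first order, the displacement of each joint is a linear function of the rigid motions of the balls. We measure all displacements relative to the rigid motion of one chosen ball $B_*.$ A pair $(y,U)$ is {\it constructible} if some linkage has a joint at $y$ whose relative displacement is the linear function $U.$

(a) {\it The pair $(y,0)$ is constructible for all $y\in O'.$} Points close to $B_*$ can be attached directly to it. If the claim holds on a non-empty open subset of a ball contained in $O',$ then every point of that ball can be attached to $d$ points of the subset. The claim follows since $O'$ is connected.

(b) {\it Suppose that $(y,U)$ is constructible, $[y,y+\tau]\subset O',$ and $v\in\R^d$ satisfies $v\cdot\tau=1.$ Then $(y+\tau,(U\cdot\tau)v)$ is constructible.} Attach $y+\tau$ to $y,$ and to $d-1$ nearby joints from (a) in directions spanning $v^\perp.$ The same construction works when $y$ is a point of a sphere, $U$ is its relative displacement, and $\tau$ is a short outward normal vector.

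Call a scalar linear function $\sigma$ {\it available} if $(y,\sigma v)$ is constructible for all $y\in O'$ and $v\in\R^d.$

(c) {\it If $(y,\sigma v)$ is constructible for one $y$ and one $v\ne0,$ then $\sigma$ is available.} Let $y'\ne y$ lie with $y$ in a ball contained in $O',$ and let $v'\ne0.$ For a generic $y_1$ in this ball, the vectors $\tau=y_1-y$ and $\tau'=y'-y_1$ are independent, $v\cdot\tau\ne0,$ and $v'\cdot\tau'\ne0.$ Choose $v_1$ with $v_1\cdot\tau=v\cdot\tau$ and $v_1\cdot\tau'=v'\cdot\tau'.$ By (b), $(y_1,\sigma v_1)$ is constructible, and then so is $(y',\sigma v').$ Iterate along a chain of balls.

By (b) and (c), the component of a constructible displacement in any direction is available. So are the components of the relative displacement of each centre $p,$ since they equal the radial components at points of $\partial B_p.$ If $\sigma_1,\sigma_2$ are available, attach $y$ by short bars in the directions $\ee_1,\dots,\ee_d$ to joints with displacements $\sigma_1\ee_1,$ $\sigma_2\ee_2,$ $0,\dots,0.$ This constructs $(y,\sigma_1\ee_1+\sigma_2\ee_2),$ so $\sigma_1+\sigma_2$ is available.

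Since $\alpha_j$ vanishes on rigid motions, it is a linear combination of the relative displacements of the centres. It is therefore available. Construct $(y,\alpha_j\ee_1)$ and $(y+s\ee_1,0),$ with $s$ small, by separate linkages, and join these two joints by a final bar. A motion of the balls extends to a length-preserving motion of all the bars if and only if $\alpha_j=0.$

Do this for every $j,$ and add all translates. Then move the joints slightly and periodically into general position, keeping the points of attachment on their spheres. Since $d\ge3,$ the bars now meet only at common ends. The final bars impose conditions $\alpha'=0,$ with $\alpha'$ as close to $\alpha$ as we wish. By B.1, $\alpha'$ is onto for every $\kappa,$ and it suffices to approximate $R_W,$ where $W_\kappa=V^N_\kappa\cap\ker\alpha'.$

\subsection*{B.3 Passage to two phases}

Prolong each bar that ends on a sphere by a short fixed segment inside the ball. Let $K_r$ be the union of the balls and the closed $r$-neighbourhoods of the prolonged bars. We apply Lemma \ref{conv} with the spaces $H_\kappa,$ the limit family $W,$ and
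\[
q^r(u,v)=k\int_{K_r\cap Q}A_0\sym u\cdot\sym v,\qquad k=r^{1/2-d}.
\]

To check (i), let $u_n\rightharpoonup u$ with $q^{r}(u_n,u_n)$ bounded, where $r=r_n\to0.$ Denote by $m_n(y)$ the mean of $u_n$ over the ball of radius $r$ about $y.$ Integration along a prolonged bar $[y,y']$ with unit direction $\tau$ gives
\begin{equation}
\label{elong}
\bigl|(m_n(y')-m_n(y))\cdot\tau\bigr|\le Cr^{(1-d)/2}k^{-1/2}=Cr^{1/4}.
\end{equation}
By Korn's inequality, $u_n$ is within $Ck^{-1/2}$ of a rigid motion in $H^1(B_p).$ In particular, $u\in V^N_\kappa.$ At an end $y$ inside $B_p,$ the Sobolev inequality shows that $m_n(y)$ differs from the value of that rigid motion by at most $Cr^{(2-d)/2}k^{-1/2}\to0.$

Proceeding through the joints in order, we deduce from (\ref{elong}) that the $m_n(y)$ converge to the displacements determined by the motions of the balls in $u.$ Applied to the final bars, (\ref{elong}) then gives $\alpha'(u)=0.$

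To check (ii), note that each element of $V^N_\kappa$ is a limit of Lipschitz elements with the same values on the balls. So let $v\in W_\kappa$ be Lipschitz. Multiply it by $e_{\kappa_n-\kappa}\circ\Phi,$ and correct it as in the proof of Lemma \ref{kernels}, using Lipschitz $z_j.$ This gives uniformly Lipschitz $v_n\in W_{\kappa_n}$ converging to $v.$

The motions of the balls in $v_n$ extend to the joints, and hence to a rigid motion of each bar, with bounded coefficients. Use these rigid motions on the balls and on the $r$-neighbourhoods of the original bars, omitting from the latter the $C_1r$-neighbourhoods of their ends. For a large constant $C_1$ the resulting functions are uniformly Lipschitz, because the pieces meet at positive angles and their motions agree at the common points. Extend them to uniformly Lipschitz $\psi_n\in H_{\kappa_n}.$

The prolonged bars have zero capacity. Hence there are periodic scalar functions $0\le\zeta_n\le1$ that equal one on their $r$-neighbourhoods and tend to zero in $H^1(Q).$ The functions $\widetilde v_n=v_n+\zeta_n(\psi_n-v_n)$ converge to $v$ in $H^1(Q)$ and equal $\psi_n$ on $K_r.$ On $K_r$ their strain is bounded and vanishes outside the $Cr$-neighbourhoods of the ends of the bars. Therefore
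\[
q^r(\widetilde v_n,\widetilde v_n)\le Ckr^d=Cr^{1/2}\to0.
\]

Lemma \ref{conv} shows that $R_A\to R_W$ uniformly in $\kappa$ for $A=(1+k\mathbf{1}_{K_r})A_0.$ The volume of $K_r\cap Q$ tends to that occupied by the balls, which is small. This completes the proof of Theorem \ref{main}. \qed

\end{document}
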